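\documentclass[11pt]{article}
\usepackage{times,fullpage,amsmath,amsthm,amssymb,hyperref}

\title{An Optimal Algorithm for\\ a Single Face in an Arrangement of Arcs:\\ Guessing Away the Inverse Ackermann Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\C}{\mathcal{C}}

\begin{document}
\maketitle

\begin{abstract}
We show that a single face in an arrangement of $n$ line segments, or of $n$ algebraic arcs of constant complexity, can be constructed in optimal $O(n\log n)$ expected time. The previous bounds, due to Chazelle, Edelsbrunner, Guibas, Sharir, and Snoeyink (SODA'91), were $O(n\alpha(n)\log n)$ for segments and $O(\lambda_{s+2}(n)\log n)$ for arcs that cross pairwise at most $s$ times. Our solution (i)~adapts the guess-and-verify decision trees of Chan, Cheng, and Zheng (SODA'24), so that a tiny subproblem pays a logarithmic price only once per \emph{distinct} arc, and (ii)~uses planar separators and Davenport--Schinzel sequences to form tiny subproblems that share few arcs.

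It follows that the lower envelope of $n$ such arcs can be constructed in optimal $O(n\log h)$ expected time, where $h$ is the output size. This bound was known for line segments, but not for general algebraic arcs.
\end{abstract}

\section{Introduction}

Given a set $S$ of $n$ arcs and a point $o$ in $\R^2$, the \emph{single face problem} asks for the connected component of $\R^2\setminus\bigcup S$ that contains $o$. It is the geometric core of motion planning with two degrees of freedom, and it includes the construction of \emph{lower envelopes} as a special case. Both problems are standard applications of Davenport--Schinzel sequences, and are treated at length in Sharir and Agarwal's book~\cite{SA95}.

The combinatorial side is well understood. If any two arcs cross at most $s$ times, a face has $O(\lambda_{s+2}(n))$ edges~\cite{GSS89}, where $\lambda_t(n)$ is the maximum length of a Davenport--Schinzel sequence of order $t$ on $n$ symbols. For segments this bound is $O(n\alpha(n))$, where $\alpha$ is the inverse Ackermann function, and it is tight~\cite{WS88}. The output size is thus well below the $\Omega(n\log n)$ lower bound that comes from sorting. The known algorithms, however, pay at least a logarithmic factor on top of the output size.

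Table~\ref{tbl} summarizes the history. Atallah~\cite{Atallah85} computed envelopes by divide-and-conquer. Hershberger~\cite{Hershberger89} lowered the order of the sequence by one, which gives $O(n\log n)$ time for segments but leaves a factor of $\alpha(n)$ already for circular arcs. For a face, the first algorithms~\cite{EGS90,GSS89} had two logarithmic factors, and Chazelle, Edelsbrunner, Guibas, Sharir, and Snoeyink~\cite{CEGSS93} removed one by randomization. To our knowledge their bound has not been improved, even for segments. (Wang~\cite{Wang26} recently gave an optimal algorithm for \emph{many} faces in an arrangement of \emph{lines}. There each face is convex, and the difficulty studied here does not arise.)

\begin{table}[ht]
\centering\small
\begin{tabular}{|l|l|ll|}\hline
authors & problem & running time & \\\hline
Atallah '85 \cite{Atallah85} & envelope, arcs & $O(\lambda_{s+2}(n)\log n)$ & det.\\
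Hershberger '89 \cite{Hershberger89} & envelope, arcs & $O(\lambda_{s+1}(n)\log n)$ & det.\\
Edelsbrunner, Guibas, and Sharir '90 \cite{EGS90} & face, segments & $O(n\alpha(n)\log^2n)$ & det.\\
Guibas, Sharir, and Sifrony '89 \cite{GSS89} & face, arcs & $O(\lambda_{s+2}(n)\log^2n)$ & det.\\
Chazelle et al.\ (SODA'91) \cite{CEGSS93} & face, arcs & $O(\lambda_{s+2}(n)\log n)$ & rand.\\
de Berg, Dobrindt, and Schwarzkopf '95 \cite{BDS95} & face, segments & $O(n\alpha(n)\log n)$ & rand.\\
Amato, Goodrich, and Ramos (STOC'95) \cite{AGR95} & face, segments & $O(n\alpha(n)^2\log n)$ & det.\\
new & face, algebraic arcs & $O(n\log n)$ & rand.\\
new & envelope, algebraic arcs & $O(n\log h)$ & rand.\\\hline
\end{tabular}
\caption{Deterministic (det.) and randomized (rand.) algorithms for a single face and for a lower envelope. Any two arcs cross at most $s$ times, and $h$ is the output size.}\label{tbl}
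\end{table}

\paragraph{New result.}
We construct a single face in $O(n\log n)$ expected time, for line segments and more generally for algebraic arcs of any constant complexity. This matches the lower bound in the algebraic decision tree model. The factor that we remove grows very slowly, but it was the only remaining gap in the complexity of the problem.

\paragraph{Technical challenges and overview.}
To see where the factor comes from, consider segments. A sampling algorithm maintains the face of a growing sample, cut into trapezoids, and records which segments cross each trapezoid. The sample doubles $\log n$ times, and at each stage an average segment may cross about $\alpha(n)$ trapezoids. In effect, every segment takes part in $\alpha(n)$ binary searches. Yet a segment is described by four real numbers, so the outcomes of these searches cannot be independent.

Chan, Cheng, and Zheng~\cite{CCZ24} showed how to exploit this kind of redundancy in their algorithm for higher-order Voronoi diagrams, building on Chan and Zheng~\cite{CZ22} and Fredman~\cite{Fredman76}. They pass to instances so small that a decision tree can be precomputed. The tree keeps track of the cells of the input space that are still possible, \emph{guesses} the answer that these cells favor, and then only \emph{verifies} it. Wrong guesses are rare, because each one eliminates many cells. As they point out, their argument has an additive overhead of $n^{1+o(1)}$. This exceeds our whole budget, and we face two obstacles.

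First, a wrong guess must cost $O(1)$ and eliminate half of the cells. We therefore do not guess a whole face. Instead, we guess the position of an arc relative to a small sample, one real coordinate at a time. With this change, a tiny instance on $N$ distinct arcs costs $O(N\log N)$ for all wrong guesses together. Each repeated occurrence of an arc costs only the much smaller price of verification.

Second, the values of $N$ must sum to $O(n)$. The usual subproblems, one per trapezoid, give a sum of $n\alpha(n)$, and nothing is gained. We work bottom-up and merge several faces at a time, so that arcs hidden in their own face have already been discarded. We also bundle the trapezoids into regions by planar separators. The region boundaries then cut each face boundary in few places. A Davenport--Schinzel sequence with \emph{few blocks} has \emph{linear} length, and this gives the required sum.

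\paragraph{More results.}
Section~\ref{sec:env} gives an $O(n\log h)$ bound for lower envelopes, which is optimal in terms of both $n$ and the output size $h$~\cite{KS86}. Chan~\cite{Chan96} achieved this for segments. For curves, the output-sensitive bound of Nielsen and Yvinec~\cite{NY98} has an extra factor of inverse Ackermann type.

\paragraph{Applications.}
We give two examples, both under the usual general position convention.
\begin{itemize}
\item For a robot with two degrees of freedom and $n$ algebraic collision constraints of constant complexity, the reachable configurations form one face of an arrangement of $O(n)$ arcs~\cite{GSS89}. This face can now be found in $O(n\log n)$ expected time.
\item Suppose that $n$ points move along polynomial trajectories of constant degree during a time interval. The successive nearest neighbors of one of them are given by a lower envelope~\cite{Atallah85}, and can now be listed in $O(n\log h)$ expected time.
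\end{itemize}

\section{Preliminaries}

An \emph{arc} is the graph of a continuous function on a closed bounded interval. It is specified by substituting a vector in $\R^c$ into a fixed first-order formula over the reals, where $c$ is a constant. The input includes a box that contains $o$ and all the arcs in its interior. A \emph{vertex} is an endpoint of an arc or a crossing of two arcs.

As in earlier work, we assume general position. Arcs meet only by crossing at interior points, no three arcs share a point, $o$ lies on no arc, and $o$ and the vertices have distinct $x$-coordinates. Any two arcs then cross at most $s=O(1)$ times.

We use the customary real RAM for algebraic arcs, with $\Theta(\log n)$-bit words for indices and random bits. A \emph{predicate} is a fixed first-order statement about $O(1)$ arcs, the point $o$, and the box. By quantifier elimination~\cite{BPR06}, it is a Boolean combination of $O(1)$ polynomial inequalities of constant degree. Evaluating it is called a \emph{test}, and takes $O(1)$ time. The functions $\log$ and $\log^*$ are taken to be at least~1.

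A \emph{Davenport--Schinzel sequence of order $t$} has no two equal adjacent symbols and no alternating subsequence $abab\cdots$ of length $t+2$. For fixed $t$, we use only the weak bound $\lambda_t(n)=O(n\log^*n)$~\cite{SA95} and the next two facts.

\begin{lemma}[\cite{GSS89,SA95}]\label{lem:ds}
Let $G$ be a face in an arrangement of $n$ arcs. Walk around one component of its boundary and list the arc of each edge. The occurrences of each arc can be divided among at most four symbols so that the list becomes a Davenport--Schinzel sequence of order $s+2$. In particular, $G$ has $O(n\log^*n)$ edges.
\end{lemma}

\begin{lemma}[\cite{ASS89,Nivasch10}]\label{lem:blocks}
For every fixed $t$ there is a constant $C$ with the following property. If a Davenport--Schinzel sequence of order $t$ on $n$ symbols can be split into $m$ contiguous blocks, none containing a repeated symbol, then its length is $O(n+m(\log^*m)^C)$.
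\end{lemma}

For $R\subseteq S$, let $F(R)$ be the face containing $o$ in the arrangement of $R$ within the box. Its \emph{vertical decomposition} $\T(R)$ is obtained by extending vertical segments from its vertices until they hit an arc or the box. We call the resulting cells \emph{trapezoids}. Each is defined by at most six arcs and has at most four neighbors across its vertical sides. The segment shared by two neighbors is a \emph{wall}. Our goal is to compute $\T(S)$ with its adjacencies. We use the previous algorithm on small samples:

\begin{lemma}[\cite{CEGSS93}; see also \cite{SA95}]\label{lem:slow}
For a set $R$ of $r$ arcs, $\T(R)$ can be computed in $O(r\log^*r\log r)$ expected time.
\end{lemma}

The \emph{conflict list} $K(\Delta)$ of a trapezoid $\Delta$ consists of the arcs of $S$ that meet its interior. A subset $M\subseteq K(\Delta)$ of $m$ arcs divides $\Delta$ into \emph{local faces}. The \emph{zone} $\Z(\Delta,M)$ is the vertical decomposition of those local faces that border a portion of $\partial\Delta$ or contain $o$. We store it with its adjacencies, and with the sorted list of its trapezoids along each vertical side of $\Delta$.

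If we clip the arcs of $M$ to $\Delta$, we get $O(m)$ subarcs, and every local face bordering $\partial\Delta$ lies in their outer face. By Lemma~\ref{lem:ds}, the zone therefore has size $O((m+1)\log^*m)$. Brute force computes it in $O((m+1)^3)$ time.

A \emph{$p$-sample} contains each arc independently with probability $p$. The following variant of Clarkson and Shor's bound~\cite{CS89} is known~\cite{AMS98,BDS95}. We include its short proof.

\begin{lemma}\label{lem:moments}
Let $\C(\cdot)$ be either $\T(\cdot)$ or $\Z(\Delta,\cdot)$. Let $R$ be a $p$-sample of a set $M$ of $m$ arcs. For every constant $t\ge0$,
\[
\E\sum_{\tau\in\C(R)}\bigl(1+p\,|K(\tau)\cap M|\bigr)^t\ =\ O\bigl((1+pm)\log^*m\bigr).
\]
\end{lemma}
\begin{proof}
Fix a possible trapezoid $\tau$. Let $D$ be the set of at most six arcs of $M$ that define it, and let $K=K(\tau)\cap M$. The event $\tau\in\C(R)$ requires $D\subseteq R$ and $K\cap R=\emptyset$. Under these two conditions, deleting other arcs from $R$ preserves the event, since faces only grow. Its probability is therefore
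\[
P_\tau(p)=p^{|D|}(1-p)^{|K|}f_\tau(p)
\]
for some nonincreasing function $f_\tau$. Since $1-p\le(1-p/2)^2$, we get $P_\tau(p)\le 2^6e^{-p|K|/2}P_\tau(p/2)$. Now $(1+z)^te^{-z/2}=O(1)$ for $z\ge0$. The expectation is thus $O(\sum_\tau P_\tau(p/2))$, and this last sum is the expected size of $\C$ on a $(p/2)$-sample.
\end{proof}

We will also use that a sum $X$ of independent 0/1 variables satisfies $\E(1+X)^t=O((1+\E X)^t)$ for constant~$t$.

\section{Decision Trees for Zones}\label{sec:tree}

A \emph{batch} is a list of trapezoids $\Delta$, each with a set $M(\Delta)\subseteq K(\Delta)$. Let $N$ be the number of \emph{distinct} arcs that belong to these sets or define these trapezoids, counting the box as one of them. We want to compute all the zones $\Z(\Delta,M(\Delta))$. Until Theorem~\ref{thm:batch} we count only tests, and all other computation is free.

Our tests will come from a fixed finite set of predicates, so there are $N^{O(1)}$ possible tests. Any assignment to the $O(N)$ real parameters of the batch determines the outcomes of all these tests. We call such a vector of outcomes a \emph{pattern}. By the standard bound on sign conditions of polynomials~\cite{BPR06}, there are $2^{O(N\log N)}$ patterns.

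A pattern is \emph{active} if it agrees with all tests performed so far on the batch. Below, every \emph{wrong guess} will cost at most two tests and will eliminate at least half of the active patterns. The true pattern always stays active, so
\begin{equation}\label{eq:wrong}
\text{all wrong guesses in a batch together cost $O(N\log N)$ tests.}
\end{equation}

The next lemma locates an arc with respect to a small set of arcs at constant cost. It combines Fredman's biased search~\cite{Fredman76}, in the amortized form used in~\cite{CZ22,CCZ24}, with the coordinate-by-coordinate elimination of Collins~\cite{Collins75}.

\begin{lemma}\label{lem:search}
Let $\Psi$ be a fixed finite set of predicates $\psi(a;\bar q)$, where $a$ is an arc and $\bar q$ is a tuple of $O(1)$ arcs. There is a constant $\kappa$ such that the following holds for any two sets $K$ and $Q$ of arcs of the batch. The values $\psi(a;\bar q)$, for all $\psi\in\Psi$, all $a\in K$, and all tuples $\bar q$ from $Q$, can be determined with $O((1+|Q|)^\kappa+|K|)$ tests, apart from wrong guesses.
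\end{lemma}
\begin{proof}
Write $a=(a_1,\ldots,a_c)$. We prove the claim, by induction on $j$, for sets $\Psi$ that depend on $a$ only through $a_1,\ldots,a_j$. If $j=0$, we simply test every tuple from $Q$.

Let $j\ge1$. For fixed $\psi$, $\bar q$, and $a_1,\ldots,a_{j-1}$, the values of $a_j$ that satisfy $\psi$ form a subset of $\R$ with $O(1)$ boundary points. Call these \emph{breakpoints}, and name each one by $\psi$, $\bar q$, and its rank. Let $\Psi'$ consist of the predicates that express the following:
\begin{itemize}
\item a named breakpoint exists;
\item $\psi$ holds at its $i$-th breakpoint;
\item $\psi$ holds on the $i$-th open interval into which its breakpoints divide $\R$;
\item one named breakpoint is smaller than another.
\end{itemize}
This is a fixed finite set of predicates that do not involve $a_j$. We apply the induction hypothesis to it.

Fix $a\in K$. We now know the sorted order of all breakpoints, over all $\psi$ and $\bar q$. They divide $\R$ into \emph{slots}, namely points and open intervals, and we know the values of all predicates of $\Psi$ in each slot. It remains to find the slot containing $a_j$.

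We include the comparisons between $a_j$ and a named breakpoint among our tests. Any assignment with an active pattern agrees with all tests so far, and hence has the same sorted order of breakpoints. Each active pattern therefore specifies one slot for $a_j$. We repeat the following:
\begin{enumerate}
\item Guess the median of the slots specified by the active patterns. This needs no tests.
\item Verify the guess by comparing $a_j$ with the ends of that slot.
\item If $a_j$ lies in the slot, stop. Otherwise we have learned that it lies strictly to one side, and at most half of the active patterns survive.
\end{enumerate}
Apart from wrong guesses, this costs at most two tests for each $a\in K$. Since the induction has $c$ steps, only finitely many predicates are used.
\end{proof}

\begin{lemma}\label{lem:zone}
For a trapezoid $\Delta$ of the batch with $|M(\Delta)|=m$, the zone $\Z(\Delta,M(\Delta))$ can be computed with an expected $O((m+1)\log^*m\log\log m)$ tests, apart from wrong guesses.
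\end{lemma}
\begin{proof}
Write $M=M(\Delta)$ and assume $m\ge1$. In this proof, conflict lists are restricted to $M$. Let $\kappa\ge3$ be the constant of Lemma~\ref{lem:search} for the predicates ``$a$ meets the interior of the trapezoid defined by $\bar q$''. There is one such predicate for each of the $O(1)$ ways to define a trapezoid.

Put $u_1=\lceil\log m\rceil$ and $u_{i+1}=\lfloor(1-1/\kappa)u_i\rfloor$. This sequence reaches $0$ after $O(\log\log m)$ steps. Take nested samples $\emptyset=M_0\subseteq M_1\subseteq\cdots$, where $M_i$ is a $p_i$-sample of $M$ with $p_i=2^{-u_i}$. The last sample is $M$ itself. For $i\ge1$,
\begin{equation}\label{eq:rates}
1/p_i=O(m)\qquad\text{and}\qquad (p_{i+1}/p_i)^\kappa=O(1/p_i).
\end{equation}

Initially $\Z(\Delta,M_0)=\{\Delta\}$. Given $\Z(\Delta,M_i)$ and its conflict lists, we obtain the same data for $M_{i+1}$ as follows.
\begin{enumerate}
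\item For each $\tau\in\Z(\Delta,M_i)$, let $Q_\tau$ consist of $K(\tau)\cap M_{i+1}$ and the $O(1)$ arcs defining $\tau$. By brute force, compute the vertical decomposition of $\tau$ induced by $K(\tau)\cap M_{i+1}$. Call its cells \emph{pieces}.
\item For each $\tau$, apply Lemma~\ref{lem:search} to $K(\tau)$ and $Q_\tau$. This gives the conflict lists of all pieces of $\tau$.
\item Connect the pieces across the walls of $\Z(\Delta,M_i)$. Keep the local faces that border $\partial\Delta$ or contain $o$. Fuse adjacent pieces that have the same floor and ceiling, and unite their conflict lists.
\end{enumerate}
This is correct because every local face of the new zone lies inside a local face of the old zone. Step~3 needs $O(1)$ tests per piece. The round therefore takes $O(\sum_\tau((1+|Q_\tau|)^\kappa+|K(\tau)|))$ tests, apart from wrong guesses.

For $i=0$ the expectation of this sum is $O(m)$. Let $i\ge1$. Given $M_i$, each arc of $K(\tau)$ joins $M_{i+1}$ independently with probability at most $p_{i+1}$. By \eqref{eq:rates},
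\[
\E\bigl[(1+|Q_\tau|)^\kappa+|K(\tau)|\ \big|\ M_i\bigr]\ =\ O\bigl((1+p_{i+1}|K(\tau)|)^\kappa+|K(\tau)|\bigr)\ =\ O\bigl(p_i^{-1}(1+p_i|K(\tau)|)^\kappa\bigr).
\]
Lemma~\ref{lem:moments} bounds the expected sum over $\tau$ by $O(p_i^{-1}(1+p_im)\log^*m)=O(m\log^*m)$. Summing over the rounds finishes the proof.
\end{proof}

For tiny batches, tests can be turned into running time by precomputation, as in~\cite{PR02,CZ22,CCZ24}. From now on, $k\ge2$ is a power of two with $k=\Theta(\log\log\log n)$.

\begin{theorem}\label{thm:batch}
After $o(n)$ preprocessing time, the following holds. For any batch with at most $k^4$ trapezoids and with $|M(\Delta)|\le k^3$ for all $\Delta$, all zones can be computed in expected time
\[
O\Bigl(N\log k\ +\ \log^*k\,\log\log k\sum_\Delta\bigl(1+|M(\Delta)|\bigr)\Bigr).
\]
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:zone} to the trapezoids in turn, keeping one set of active patterns for the whole batch. Since $N=O(k^7)$, that lemma and \eqref{eq:wrong} give the stated bound on the number of tests.

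Number the arcs of the batch $1,\ldots,N$. The \emph{description} of the batch says which numbers define each trapezoid, and how, and which numbers belong to each set $M(\Delta)$. The description and the random bits together occupy $k^{O(1)}$ bits. Once they are fixed, the execution depends only on the pattern. On a valid input it takes $2^{k^{O(1)}}$ steps, given the list of patterns.

In the preprocessing, we list all patterns for each $N=O(k^7)$ by a decision procedure for the reals~\cite{Collins75}, in $2^{2^{k^{O(1)}}}$ time. For each description and each string of random bits, we then simulate the algorithm on each pattern, abandoning runs that exceed the step bound. We merge the resulting sequences of tests into a binary tree and store the outputs at its leaves. All this takes $o(n)$ time.

Given an actual batch, we number its arcs and form its description in linear time. We draw one random word, look up the tree, and follow it at $O(1)$ time per test. Finally we copy the zones from the leaf, in $O(\log^*k\sum_\Delta(1+|M(\Delta)|))$ time.
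\end{proof}

\section{Merging Algorithm}\label{sec:merge}

To profit from Theorem~\ref{thm:batch}, we need batches that share few arcs. The reason that such batches exist is the following.

\begin{observation}\label{obs:repeat}
Let $G$ be a face in an arrangement of $n$ arcs. Cut the closed walks around its boundary components at $x$ places in total. The number of pairs $(a,w)$, where $w$ is one of the resulting walks and $a$ is an arc appearing on $w$, is $O(n+x(\log^*x)^C)$ for a constant $C$.
\end{observation}
\begin{proof}
An arc is connected and disjoint from $G$, so it appears on at most one boundary component. The uncut components therefore contribute at most $n$ pairs.

There are at most $x$ other components. Concatenate their sequences from Lemma~\ref{lem:ds}. The alphabets are disjoint, so the result is a Davenport--Schinzel sequence of order $s+2$ on at most $4n$ symbols. Assign each edge to the walk on which it begins; this loses at most $x$ pairs. The cuts and the ends of the components now divide the sequence into at most $2x$ intervals.

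In each interval, keep one occurrence of each symbol. Then, going from left to right, delete the first symbol of an interval if it equals the preceding symbol. This deletes at most $2x$ more symbols and leaves a Davenport--Schinzel sequence with at most $2x$ blocks. Lemma~\ref{lem:blocks} bounds its length.
\end{proof}

We need two more tools. The first is obtained by removing recursive separators and making each removed vertex a region of its own.

\begin{lemma}[Planar separators \cite{LT80}]\label{lem:sep}
Given a planar graph of bounded degree with $V$ vertices and a parameter $t$, we can partition the vertices into \emph{regions} of size at most $t$, so that $O(V/\sqrt t)$ edges join different regions. This takes $O(V\log V)$ time.
\end{lemma}

\begin{lemma}\label{lem:overlay}
Let $R\subseteq R'$. Given $\T(R)$ and $\T(R')$, we can list all pairs $(\sigma,\Delta)\in\T(R')\times\T(R)$ with intersecting interiors in time
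\[
O\Bigl(|\T(R')|+\sum_{\Delta\in\T(R)}\bigl(1+|K(\Delta)\cap R'|\bigr)\Bigr).
\]
\end{lemma}
\begin{proof}
A trapezoid $\sigma$ lies in $F(R)$ and is not crossed by any arc of $R$. Any wall of $\T(R)$ that meets its interior thus cuts it from floor to ceiling. So the trapezoids $\Delta$ meeting $\sigma$ form a left-to-right chain of neighbors. From one member of this chain we can walk to all the others in $O(1)$ time each, and the ends of the chain give a starting member for each neighbor of $\sigma$. A graph search from $o$ therefore lists all pairs.

The arcs of $R'$ divide a wall of $\Delta$ into at most $1+|K(\Delta)\cap R'|$ intervals, and each interval cuts at most one $\sigma$. This bounds the number of pairs.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
A single face in an arrangement of $n$ arcs, together with its vertical decomposition, can be computed in $O(n\log n)$ expected time.
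\end{theorem}
\begin{proof}
Let $J=\lfloor\log_kn\rfloor$. Give each arc two independent labels, uniformly distributed in $\{0,\ldots,k^J-1\}$. For $1\le j\le J$, we define groups and samples.
\begin{itemize}
\item The $k^{J-j}$ \emph{level-$j$ groups} partition the arcs by the value of $\lfloor\text{first label}/k^j\rfloor$. Each level-$(j+1)$ group is the union of $k$ level-$j$ groups, its \emph{children}.
\item The sample $R_j$ consists of the arcs whose second label is less than $k^{j-1}$. Thus $R_j\subseteq R_{j+1}$.
\end{itemize}
We compute every $\T(R_j)$ by Lemma~\ref{lem:slow}. We apply Lemma~\ref{lem:sep} with $t=k^4$ to its adjacency graph, and call a wall between different regions a \emph{border}. Since $\sum_j\E|R_j|=O(n/k)$, all this takes $O((n/k)\log^*n\log n)=O(n\log n)$ expected time.

For $j=1,\ldots,J$, we will compute $\T(B\cup R_j)$ for every level-$j$ group $B$. At level $J$ this is the desired $\T(S)$. At level $1$ there are at most $n$ groups, and each set $B\cup R_1$ is a sample of expected size $O(k^2)$. Brute force then takes $O(nk^6)=O(n\log n)$ expected time.

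\paragraph{Merging the children.}
Fix a level-$(j+1)$ group with children $A_1,\ldots,A_k$. Write
\[
R=R_j,\qquad A_0=R_{j+1},\qquad A=A_0\cup A_1\cup\cdots\cup A_k,\qquad G_i=F(A_i\cup R).
\]
We already know $\T(A_i\cup R)$ for $i=0,\ldots,k$, and we want $\T(A)$.
\begin{enumerate}
\item For each $i$, overlay $\T(A_i\cup R)$ with $\T(R)$ by Lemma~\ref{lem:overlay}. For $\Delta\in\T(R)$, let $L_i(\Delta)$ be the set of arcs of $A_i\setminus R$ that form the floor or ceiling of some trapezoid $\sigma\in\T(A_i\cup R)$ meeting $\Delta$. Set $M(\Delta)=\bigcup_iL_i(\Delta)$, so that $M(\Delta)\subseteq K(\Delta)\cap A$.
\item If $|M(\Delta)|>k^3$, compute $\Z(\Delta,M(\Delta))$ by brute force. In each region, the remaining trapezoids form one batch. Compute their zones by Theorem~\ref{thm:batch}.
\item Along each wall of $\T(R)$, merge the sorted lists of zone trapezoids on its two sides, and connect those whose sides overlap. Find all zone trapezoids reachable from $o$. Among them, fuse adjacent trapezoids that have the same floor and ceiling.
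\end{enumerate}

To prove correctness, let $X$ be the union, over all $\Delta$, of the arcs of $M(\Delta)$ clipped to the closure of $\Delta$. Consider an edge of $F(A)$ that lies on an arc $a\in A_i\setminus R$. Since $F(A)\subseteq G_i$, this edge lies on the boundary of $G_i$. Hence $a\in L_i(\Delta)$ for every $\Delta$ whose interior the edge meets. It follows that
\[
\partial F(A)\ \subseteq\ X\cup\partial F(R).
\]
On the other hand, $X$ is disjoint from $F(A)$. So $F(A)$ is exactly the component of $F(R)\setminus X$ that contains $o$.

Because $F(A)$ is connected, each local face contained in it either contains $o$ or borders a wall. All these local faces therefore belong to the computed zones. The search in step~3 thus finds precisely the trapezoids of $\T(A)$, cut by the walls of $\T(R)$, and fusing removes these extra cuts.

\paragraph{Sizes of the conflict lists.}
The set $R$ is a $p$-sample with $p=k^{j-1-J}$, and $pn\ge1$. Let $n'=pk^2n$ be the expected size of the group being built. Put
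\[
V=|\T(R)|,\qquad m_\Delta=|K(\Delta)\cap A|,\qquad W=\sum_{\Delta:\,m_\Delta>k^3}m_\Delta^3 .
\]
Given $R$, each other arc belongs to $A$ independently with probability at most $2pk^2$. For constant $t$, Lemma~\ref{lem:moments} therefore gives
\[
\E\sum_{\Delta\in\T(R)}(1+m_\Delta)^t\ =\ O\Bigl(k^{2t}\,\E\sum_{\Delta}(1+p|K(\Delta)|)^t\Bigr)\ =\ O(k^{2t-2}\,n'\log^*n).
\]
We use this with $t=0$, $1$, and $8$, noting that $W\le k^{-15}\sum_\Delta m_\Delta^8$:
\begin{equation}\label{eq:sizes}
\E V=O\Bigl(\frac{n'\log^*n}{k^2}\Bigr),\qquad \E\sum_\Delta(1+m_\Delta)=O(n'\log^*n),\qquad \E W=O\Bigl(\frac{n'\log^*n}{k}\Bigr).
\end{equation}
We also have $\E\sum_{i=0}^k(1+|A_i\cup R|)=O(n')$.

\paragraph{Counting distinct arcs.}
Let $N_\rho$ be the number of distinct arcs in the batch of region $\rho$. We claim that
\begin{equation}\label{eq:distinct}
\E\sum_\rho N_\rho\ =\ O(n').
\end{equation}
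The arcs that define the trapezoids contribute $O(V)$. For the other arcs, fix $i$ and walk around the boundary of $G_i$. Cut the walk whenever it visits a border, including the endpoints of a border. Let $x_i$ be the number of cuts.

Between two cuts, the trapezoids of $\T(R)$ on the $G_i$ side of the walk all belong to one region. The same holds along an uncut component. By Observation~\ref{obs:repeat}, the number of pairs $(a,\rho)$ with $a\in L_i(\Delta)$ for some $\Delta\in\rho$ is thus
\[
O\bigl(|A_i\cup R|+x_i(\log^*n)^C\bigr).
\]

A border of a trapezoid $\Delta$ contains at most $2+|K(\Delta)\cap A_i|$ points of $\partial G_i$, and the walk visits each of them $O(1)$ times. Every arc lies in at most two of the sets $A_i$. Over all $i$, this border therefore causes $O(k+m_\Delta)$ cuts. There are $O(V/k^2)$ borders, and each trapezoid has at most four. Treating the trapezoids with $m_\Delta>k^3$ separately, we obtain
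\[
\sum_{i=0}^kx_i\ =\ O\Bigl(\frac{V}{k^2}\cdot k^3+W\Bigr).
\]
By \eqref{eq:sizes}, the expectation of this sum is $O(n'\log^*n/k)$. Since $(\log^*n)^{C+1}=O(k)$, the claim \eqref{eq:distinct} follows.

\paragraph{Running time analysis.}
By Lemmas~\ref{lem:ds} and~\ref{lem:overlay}, step~1 takes time
\[
O\Bigl(\log^*n\sum_i(1+|A_i\cup R|)+kV+\sum_\Delta m_\Delta\Bigr),
\]
which has expectation $O(n'\log^*n)$. The brute-force part of step~2 takes $O(W)$ time. By Theorem~\ref{thm:batch}, \eqref{eq:sizes}, and \eqref{eq:distinct}, the batches take expected time
\[
O\bigl(n'\log k\ +\ n'\log^*n\,\log^*k\,\log\log k\bigr)\ =\ O(n'\log k),
\]
because $\log k=\Theta(\log\log\log\log n)$. Step~3 is linear in the total size of the zones, which has expectation $O(n'\log^*n\log^*k)$.

One merge thus takes $O(n'\log k)$ expected time. There are $n/n'$ merges at this level, for a total of $O(n\log k)$. Summing over the $J\le\log n/\log k$ levels gives $O(n\log n)$.
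\end{proof}

\section{Output-Sensitive Envelope Algorithm}\label{sec:env}

Place $o$ below all the arcs. The trapezoids of $\T(S)$ that rest on the bottom of the box have the lower envelope as their ceilings. Theorem~\ref{thm:main} therefore computes the envelope in $O(n\log n)$ expected time. For small envelopes, we use Chan's grouping technique~\cite{Chan96} together with range searching in the parameter space.

\begin{lemma}[Semialgebraic range searching \cite{AM94}]\label{lem:range}
For ranges of any fixed description complexity in $\R^c$, there is a constant $\delta>0$ with the following property. Any $g$ weighted points can be preprocessed in $O(g\log g)$ time, so that a minimum-weight point in a query range can be found in $O(g^{1-\delta})$ time.
\end{lemma}

\begin{theorem}
The lower envelope of $n$ arcs can be computed in $O(n\log h)$ expected time, where $h$ is the number of its edges.
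\end{theorem}
\begin{proof}
Regard the top of the box as one more arc, so that the envelope is defined everywhere. Let $H$ be an estimate for $h$, and put $g=\lceil H^{2/\delta}\rceil$. If $g>n$, run the algorithm of Theorem~\ref{thm:main}. Otherwise, split the arcs into $O(n/g)$ groups of size at most $g$. In each group, use a random permutation as weights and build the structure of Lemma~\ref{lem:range}.

We trace the envelope from left to right, for at most $H$ edges. From the current breakpoint $\xi$, two minimizations give the next edge:
\begin{enumerate}
\item Find the arc $a$ that is lowest just to the right of $\xi$.
\item Find the arc that first appears below $a$ to the right of $\xi$. The edge ends there or at the right endpoint of $a$, whichever comes first.
\end{enumerate}
In both cases, the arcs that are better than a given candidate form a semialgebraic range of constant complexity. Within a group, we start with the arc of minimum weight and repeatedly replace the candidate by the minimum-weight arc that is better. The candidates are successive records in a random order, so their expected number is $O(\log g)$. We then take the best candidate over all groups. The attempt costs
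\[
O\bigl(n\log g+H\cdot(n/g)\,g^{1-\delta}\log g\bigr)\ =\ O(n\log H)
\]
in expectation.

We try $H=2^{2^i}$ for $i=0,1,\ldots$ until an attempt finishes. The last estimate satisfies $\log H=O(\log h)$, and the costs grow geometrically. If Theorem~\ref{thm:main} is invoked, then $\log n=O(\log H)$, so its cost is also $O(n\log h)$.
\end{proof}

\section{Final Remarks}

The assumption that the arcs are algebraic is used twice in Section~\ref{sec:tree}: to bound the number of patterns, and to locate an arc one coordinate at a time. The earlier algorithms in Table~\ref{tbl} work for arbitrary arcs with at most $s$ pairwise crossings, given constant-time primitives. We do not know whether $O(n\log n)$ time is possible in that more general setting.

Our algorithm always returns the correct face, but it uses randomization both in the merging scheme and inside the decision trees. A deterministic $O(n\log n)$ bound for a single face remains open, even for segments. The precomputed trees also make the algorithm unsuitable for practical use.

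Finally, the guess-and-verify method is not confined to problems that take much more than $n\log n$ time. What it needs is that wrong guesses are cheap, and that the tiny instances of each level contain only linearly many unknowns in total. It would be interesting to find other algorithms whose inverse Ackermann factors can be removed in this way.

\end{document}
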